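# Positivity of degeneracy locus formulas for all acyclic quivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2007 Buch conjectured that the universal Chern class formula of every degeneracy locus of every acyclic quiver has nonnegative coefficients. He also conjectured that its K-theoretic version is finite, and has alternating signs when the locus has rational singularities. We prove nonnegativity over any field and the alternation of signs over $\mathbb C$. We prove finiteness for loci with rational singularities and show that it fails in general. The theorems extend to orthogonal and symplectic quivers. For type A quivers of arbitrary orientation we also give a positive combinatorial rule.

## 1. Introduction

The degeneracy locus problem asks for a formula for the class of a locus defined by maps of vector bundles, in terms of the Chern classes of those bundles. For two flags of bundles, positive solutions were given by Buch, Kresch, Tamvakis and Yong [BKTY] in type A and by Tamvakis [T1, T2] in the other classical types. The type A solution [T2, Theorem 1.2] is a formula for a linearly oriented quiver. We show that its positivity holds for every quiver without oriented cycles and every invariant condition on the maps.

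Let $Q$ be such a quiver, with vertices $1,\dots,n$. Fix vector spaces $E_i$ of dimension $e_i$, and put
$$M_i=\bigoplus_{\text{arrows }j\to i}E_j,\qquad V=\bigoplus_i\operatorname{Hom}(M_i,E_i),\qquad \mathbb G=\prod_i GL(E_i).$$
A *quiver cycle* is a $\mathbb G$-stable irreducible closed subvariety $\Omega\subset V$. Let $d$ be its codimension. Buch [B3] defines the *quiver coefficients* $c_\mu(\Omega)\in\mathbb Z$ by the unique, possibly infinite, expansion
$$[\mathcal O_\Omega]=\sum_\mu c_\mu(\Omega)\prod_i G_{\mu_i}(E_i-M_i)$$
in equivariant K-theory. Here $G_\lambda$ is a stable Grothendieck polynomial, and $\mu=(\mu_1,\dots,\mu_n)$ runs over sequences of partitions with $\ell(\mu_i)\le e_i$. Write $|\mu|=\sum|\mu_i|$. The lowest terms give the Chern class formula
$$[\Omega]=\sum_{|\mu|=d}c_\mu(\Omega)\prod_i s_{\mu_i}(E_i-M_i).$$
Substituting vector bundles for the $E_i$ gives the degeneracy locus formulas [B3, §4].

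**Conjecture** (Buch [B3, Conjecture 1.1]). *For every quiver cycle $\Omega$:*

- *(a) only finitely many $c_\mu(\Omega)$ are nonzero;*
- *(b) $c_\mu(\Omega)\ge0$ whenever $|\mu|=d$;*
- *(c) if $\Omega$ has rational singularities, then $(-1)^{|\mu|-d}c_\mu(\Omega)\ge0$ for all $\mu$.*

### Previous results

For the quiver $1\to2\to\dots\to n$, part (b) is a conjecture of Buch and Fulton [BF]. It was proved by Knutson, Miller and Shimozono [KMS]. Part (c) for that quiver was proved by Buch [B2] and Miller [Mi].

Buch [B3] proved the full conjecture in type $A_3$, and part (a) for orbit closures of Dynkin quivers that have rational singularities. The formulas of Buch [B3], Rimányi [Ri] and Allman [Al] for Dynkin quivers involve cancellation. For type A quivers of arbitrary orientation there are positive formulas in the Chern *roots* [BR, KKR]. Buch notes in [B3] that he could not relate the formula of [BR] to the signs of the $c_\mu$. To my knowledge, (b) and (c) were open even for type A quivers of arbitrary orientation.

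### New results

**Theorem 1.** *Let $Q$ be any quiver without oriented cycles.*

1. *Part (b) of Buch's conjecture holds over any field.*
2. *Part (c) holds over $\mathbb C$.*
3. *Over $\mathbb C$, part (a) holds if $\Omega$ has rational singularities. It is false without this hypothesis.*

Orbit closures of types A and D have rational singularities [BZ], so all three parts hold for them. We do not address (c) in positive characteristic.

Buch asked for a geometric principle behind his conjecture, and pointed to an analogy with Brion's positivity theorem for flag varieties. Theorem 2 supplies this principle: quiver coefficients are the Schubert coefficients of a subvariety of a product of Grassmannians. That theorem also allows bilinear forms, higher tensors, and a base flag variety of any Lie type. Section 6 applies it to orthogonal and symplectic loci.

Theorem 3, in Section 7, gives a positive combinatorial rule for the coefficients with $|\mu|=d$ in type A with arbitrary orientation.

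Here is the idea of the proof. On a product of Grassmannians with quotient bundles $\mathcal Q_i$, we would like a quiver of bundles with $\mathcal E_i-\mathcal M_i=\mathcal Q_i$ up to trivial bundles. So we define $\mathcal E_i$ inductively as the cokernel of a general map $\mathcal O^{\operatorname{rank}\mathcal M_i}\to\mathcal M_i\oplus\mathcal Q_i$. These cokernels need not be locally free, and we replace them by vector bundles on a birational model. An interpolation identity shows that this replacement introduces no error when $\ell(\mu_i)\le e_i$, which is exactly Buch's range.

We work over $\mathbb C$ unless stated otherwise.

## 2. The general theorem

### Grothendieck polynomials

The stable Grothendieck polynomial is $G_\lambda(x)=\sum_S(-1)^{|S|-|\lambda|}x^S$, summed over set-valued tableaux $S$ of shape $\lambda$. Let $A$ and $B$ be bundles or representations with K-theoretic roots $a_k$ and $b_k$. Then $\lambda_{-1}(A)=\prod(1-a_k)$, and
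$$G_\nu(A-B)=\sum_{\lambda,\tau\subset\nu}d^\nu_{\lambda\tau}\,G_\lambda(1-a_1^{-1},1-a_2^{-1},\dots)\,G_{\tau'}(1-b_1,1-b_2,\dots),\tag{1}$$
where the $d^\nu_{\lambda\tau}$ are Buch's coproduct constants. We use the following facts; see [B1] and [B3, §§2–3].

- **(G1)** Each monomial of degree $k$ in $G_\lambda(x)$ has sign $(-1)^{k-|\lambda|}$. The lowest-degree part is $s_\lambda(x)$.
- **(G2)** $G_\nu(A-B)$ depends only on the classes of $A$ and $B$. It is unchanged when the same bundle is added to both. Its leading term is $s_\nu(A-B)$.
- **(G3)** $G_\nu(A-B)$ is a symmetric polynomial in the $b_k$, of degree at most $\ell(\nu)$ in each. Setting all $b_k=1$ gives $G_\nu(A)$.
- **(G4)** Let $\mathcal Q$ be the universal rank $e$ quotient of $\mathbb C^N$ on a Grassmannian. The classes $G_\lambda(\mathcal Q)$ with $\lambda$ inside the $e\times(N-e)$ rectangle are the Schubert structure sheaf classes, of codimension $|\lambda|$. The other $G_\lambda(\mathcal Q)$ vanish.

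The degree bound in (G3) follows from (1). An integer occurs at most once in each column of a set-valued tableau, and $\tau'$ has at most $\ell(\nu)$ columns.

### Brion's theorem

For a closed subvariety $W$ of a smooth variety, choose a resolution $\rho:\widetilde W\to W$ and set
$$\kappa(W)=\sum_j(-1)^j[R^j\rho_*\mathcal O_{\widetilde W}].$$
In the presence of a group action we use an equivariant resolution and equivariant K-theory. The class $\kappa(W)$ is independent of the resolution and has leading term $[W]$. It equals $[\mathcal O_W]$ if $W$ has rational singularities.

On a flag variety, let $\mathcal O^w$ denote the Schubert structure sheaf classes, and let $|w|$ be the codimension of the corresponding Schubert variety.

**Brion's theorem** ([Br, Theorem 1], with its extension to arbitrary subvarieties stated in the introduction there). *Let $W$ be a closed subvariety of pure codimension $d$ in a complex flag variety. If $\kappa(W)=\sum b_w\mathcal O^w$, then $(-1)^{|w|-d}b_w\ge0$.*

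### Triangular systems

Fix a flag variety $X_0$ of any Lie type, possibly a point, and globally generated vector bundles $U_1,\dots,U_r$ on it. A *polynomial expression* is a finite direct sum of tensor products of Schur functors applied to $U_1,\dots,U_r,E_1,\dots,E_n$. The empty product is the trivial line.

A *triangular system* consists of polynomial expressions $M_1,\dots,M_n,T$ such that $M_i$ does not involve $E_i,\dots,E_n$. Put $m_i=\operatorname{rank}M_i$. Let $V$ be the total space of the $\mathbb G$-equivariant bundle
$$T\oplus\bigoplus_i\operatorname{Hom}(M_i,E_i)$$
on $X_0$, where $\mathbb G$ acts trivially on $X_0$. After renumbering its vertices, an acyclic quiver is a triangular system with $X_0$ a point and $T=0$.

Let $R=K_{\mathbb G}(V)=K(X_0)\otimes R(\mathbb G)$. If $a^i_k$ are the roots of $E_i$, put $x^i_k=1-(a^i_k)^{-1}$. Then $R(\mathbb G)$ consists of the elements of $\mathbb Z[x^i_k,(1-x^i_k)^{-1}]$ that are symmetric in each set $x^i$. Filter $R$ by giving $\mathcal O^wx^\alpha$ degree $|w|+|\alpha|$, and let $\widehat R$ be the completion.

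Every $f\in\widehat R$ has a unique expansion
$$f=\sum_{w,\mu}c_{w,\mu}(f)\;\mathcal O^w\prod_iG_{\mu_i}(E_i-M_i),\qquad \ell(\mu_i)\le e_i.\tag{2}$$
Indeed, the leading terms of these products form a $\mathbb Z$-basis of the associated graded ring $A^*(X_0)\otimes A^*(B\mathbb G)$. This follows by induction on $n$ from
$$s_\nu(E_n-M_n)=s_\nu(E_n)+\sum_{\lambda\subsetneq\nu}s_\lambda(E_n)\,s_{\nu/\lambda}(-M_n).$$

For $N\ge\max e_i$, put
$$X=X_0\times\operatorname{Gr}_1\times\dots\times\operatorname{Gr}_n,$$
where $\operatorname{Gr}_i$ parametrizes rank $e_i$ quotients $\mathcal Q_i$ of $\mathbb C^N$. This is again a flag variety.

**Theorem 2.** *Let $V$ come from a triangular system. Let $\Omega\subset V$ be a $\mathbb G$-stable irreducible closed subvariety of codimension $d$, and put $c_{w,\mu}=c_{w,\mu}(\kappa(\Omega))$.*

1. *For each $N$ there is a closed subvariety $\Omega_N\subset X$ of pure codimension $d$, possibly reducible or empty, such that*
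$$\kappa(\Omega_N)=\sum_{w,\mu}c_{w,\mu}\,\mathcal O^w\prod_iG_{\mu_i}(\mathcal Q_i).$$
2. *We have $(-1)^{|w|+|\mu|-d}c_{w,\mu}\ge0$ for all $w$ and $\mu$.*
3. *Only finitely many $c_{w,\mu}$ are nonzero.*

When $X_0$ is a point and all $M_i$ vanish, the lowest-degree case of part 2 is the positivity theorem of Pragacz and Weber for invariant cones [PW].

## 3. A tower of Grassmann bundles

Let $\mathcal W$ be a bundle of rank $m+e$ on a smooth variety, with roots $w_1,\dots,w_{m+e}$. Let $\pi$ be the projection from its Grassmann bundle of rank $e$ quotients, with universal sequence $0\to\mathcal K\to\mathcal W\to\mathcal E\to0$. For a Laurent polynomial $\psi$ that is separately symmetric in the roots of $\mathcal K$ and of $\mathcal E$, the standard localization formula is
$$\pi_*\psi(\mathcal K;\mathcal E)=\sum_{|I|=m}\frac{\psi(w_I;w_{I^c})}{\prod_{i\in I,\,j\notin I}(1-w_i/w_j)}.\tag{3}$$
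The right side is a symmetric Laurent polynomial in the $w_j$.

**Lemma 3.1.** *Let $\phi(t_1,\dots,t_m)$ be a symmetric polynomial of degree at most $e$ in each variable, with coefficients in the K-theory of the base. Then*
$$\pi_*\big(\phi(\mathcal K)\,\lambda_{-1}(\mathcal E^*)^m\big)=\phi(1,\dots,1).$$

*Proof.* By the projection formula, we may assume that $\phi$ has integer coefficients. We use symmetric Lagrange interpolation, as in [CL]. Regard the $w_j$ as indeterminates. Over $\mathbb Q(w_1,\dots,w_{m+e})$, the symmetric polynomials of degree at most $e$ in each of $t_1,\dots,t_m$ form a space of dimension $\binom{m+e}{m}$. It contains the polynomials
$$L_I(t)=\frac{\prod_{k=1}^m\prod_{j\notin I}(1-t_k/w_j)}{\prod_{i\in I,\,j\notin I}(1-w_i/w_j)},\qquad |I|=m.$$
These satisfy $L_I(w_J)=\delta_{IJ}$. Hence they form a basis, and $\phi(t)=\sum_I\phi(w_I)L_I(t)$. Set all $t_k=1$ and compare with (3). ∎

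Now construct a tower
$$\pi:Y=Y_n\to Y_{n-1}\to\dots\to Y_0=X.$$
Suppose that $\mathcal E_1,\dots,\mathcal E_{i-1}$ have been defined on $Y_{i-1}$. Substitute them into $M_i$ to obtain a bundle $\mathcal M_i$, and put $\mathcal W_i=\mathcal M_i\oplus\mathcal Q_i$. Let $Y_i$ be the Grassmann bundle of rank $e_i$ quotients of $\mathcal W_i$, with universal sequence
$$0\to\mathcal K_i\to\mathcal M_i\oplus\mathcal Q_i\to\mathcal E_i\to0.\tag{4}$$
This is a variant of the towers that describe framed quiver moduli spaces [Re, Cr].

We have $\operatorname{rank}\mathcal K_i=m_i$ and $\dim Y=\dim X+\sum m_ie_i$. Let $\mathcal T$ be the bundle obtained by substituting the $\mathcal E_i$ into $T$. By induction, the bundles $\mathcal W_i$, $\mathcal E_i$ and $\mathcal T$ are globally generated.

For $f\in R$, write $f(\mathcal E)\in K(Y)$ and $f(\mathcal Q)\in K(X)$ for the results of substituting $\mathcal E_i$ or $\mathcal Q_i$ for $E_i$. Both substitutions kill all terms of sufficiently high degree, so they extend to $\widehat R$. Define
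$$f^\sharp=\sum_{w,\mu}c_{w,\mu}(f)\,\mathcal O^w\prod_iG_{\mu_i}(E_i)\in\widehat R.$$

**Proposition 3.2.** *For every $f\in\widehat R$,*
$$\pi_*\Big(f(\mathcal E)\prod_i\lambda_{-1}(\mathcal E_i^*)^{m_i}\Big)=f^\sharp(\mathcal Q).\tag{5}$$
*If $f\in R$, then $f^\sharp\in R$.*

*Proof.* It suffices to prove (5) for a single product in (2). By (4) and (G2),
$$G_{\mu_i}(\mathcal E_i-\mathcal M_i)=G_{\mu_i}(\mathcal Q_i-\mathcal K_i).$$
By (G3), the right side has degree at most $\ell(\mu_i)\le e_i$ in each root of $\mathcal K_i$. Lemma 3.1 therefore shows that pushforward along $Y_i\to Y_{i-1}$ sends
$$G_{\mu_i}(\mathcal E_i-\mathcal M_i)\,\lambda_{-1}(\mathcal E_i^*)^{m_i}\quad\text{to}\quad G_{\mu_i}(\mathcal Q_i).$$
Apply this for $i=n,n-1,\dots,1$. At step $i$, all the other factors are pulled back from $Y_{i-1}$. This proves (5).

If $f\in R$, we can also compute the left side of (5) by applying (3) a total of $n$ times. Each step turns a Laurent polynomial into a Laurent polynomial, by a formula that does not involve $N$. So there is one element $f'\in R$ such that the left side is $f'(\mathcal Q)$ for all $N$. Thus $(f'-f^\sharp)(\mathcal Q)=0$ for all $N$. Expanding $f'-f^\sharp$ in the products $\mathcal O^w\prod G_{\mu_i}(E_i)$ and using (G4) gives $f^\sharp=f'$. ∎

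## 4. Realization and signs

We prove parts 1 and 2 of Theorem 2. Put $\kappa=\kappa(\Omega)$, and let $\rho:\widetilde\Omega\to\Omega$ be an equivariant resolution.

**Step 1: transfer $\Omega$ to the tower.** Let $P\to Y$ be the principal $\mathbb G$-bundle of isomorphisms $\mathcal E_i\cong E_i$. A point of $P$ is a point of $X$ together with surjections $M_i\oplus\mathcal Q_i\to E_i$ for all $i$. So $P$ is open in the vector bundle $\bigoplus_i\operatorname{Hom}(M_i\oplus\mathcal Q_i,E_i)$ over $X$. Forgetting the $\mathcal Q_i$ and their maps therefore gives a smooth equivariant morphism
$$P\times_{X_0}T\longrightarrow V.$$

Pull back $\widetilde\Omega\to V$ along this morphism, and take the quotient by $\mathbb G$. We obtain a proper morphism $g:Z\to|\mathcal T|$, where $|\mathcal T|$ is the total space of $\mathcal T$ over $Y$. By smooth base change it has the following properties.

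- $Z$ is smooth of pure dimension $\dim|\mathcal T|-d$.
- $g_*[\mathcal O_Z]$ is the pullback of $\kappa(\mathcal E)$ from $Y$.
- $g$ is injective on a dense open subset $Z^\circ$, namely the preimage of the locus where $\rho$ is an isomorphism.

Let $y:Z\to Y$ be $g$ followed by the projection.

**Step 2: cut by general sections.** Consider the finite-dimensional vector space
$$\Sigma=H^0(Y,\mathcal T)\times\prod_iH^0(Y_{i-1},\mathcal W_i)^{m_i}.$$
Write its elements as $s=(s_0,s_1,\dots,s_n)$, where $s_i:\mathcal O^{m_i}\to\mathcal W_i$ for $i\ge1$. Define closed subschemes $Z_s\subset Z_s'\subset Z$ by
$$Z'_s=\{z: g(z)=s_0(y(z))\},$$
$$Z_s=\{z\in Z_s':\ \operatorname{im}s_i\subset\mathcal K_i\text{ at }y(z),\text{ for all }i\ge1\}.$$

Let $I=\{(z,s):z\in Z_s\}\subset Z\times\Sigma$. By global generation, for fixed $z$ the equations are $\operatorname{rank}\mathcal T+\sum m_ie_i$ independent affine-linear conditions on $s$. Hence $I$ is an affine-space bundle over $Z$. It is smooth of pure dimension $\dim\Sigma+\dim X-d$.

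By generic smoothness, for general $s$ the scheme $Z_s$ is empty or smooth of pure dimension $\dim X-d$. The same argument shows that $Z_s'$ is empty or smooth of pure dimension $\dim Y-d$.

The map $Z_s'\to Y$ is the base change of $g$ along $s_0:Y\to|\mathcal T|$, so it is proper. This base change is Tor-independent, because $Z_s'$ has the expected codimension in the smooth variety $Z$. Hence $y_*[\mathcal O_{Z_s'}]=\kappa(\mathcal E)$.

Inside $Z'_s$, the scheme $Z_s$ is the zero scheme of a regular section of $\bigoplus_i\mathcal E_i^{\oplus m_i}$. Put $h=\pi\circ y:Z_s\to X$. The Koszul resolution and (5) give
$$h_*[\mathcal O_{Z_s}]=\pi_*\Big(\kappa(\mathcal E)\prod_i\lambda_{-1}(\mathcal E_i^*)^{m_i}\Big)=\kappa^\sharp(\mathcal Q).\tag{6}$$

**Step 3: $h$ is birational onto its image.** Let $I^\circ\subset I$ be the open set where $z\in Z^\circ$ and each $s_i$ maps $\mathbb C^{m_i}$ isomorphically onto the fibre of $\mathcal K_i$ at $y(z)$. Since $\mathcal W_i$ is globally generated and $\mathcal K_i$ has rank $m_i$, this set meets every fibre of $I\to Z$ over $Z^\circ$. So it is dense in $I$.

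It follows that $\dim(I\setminus I^\circ)<\dim I$. For general $s$, the set $Z_s^\circ=\{z:(z,s)\in I^\circ\}$ is therefore dense in every component of $Z_s$.

We claim that $h$ is injective on $Z_s^\circ$. Let $z\in Z_s^\circ$, and let $y_i$ be its image in $Y_i$. The point $y_i$ consists of $y_{i-1}$ together with the subspace $\mathcal K_i=\operatorname{im}s_i(y_{i-1})$. Thus $y_0=h(z)$ determines $y_1,\dots,y_n$ in turn. It then determines $g(z)=s_0(y_n)$, and hence $z$.

In characteristic zero, it follows that $h$ is a resolution of $\Omega_N:=h(Z_s)$, and that $\Omega_N$ has pure codimension $d$. Equation (6) is now part 1 of Theorem 2.

Given $\mu$, choose $N$ so large that each $\mu_i$ fits in the $e_i\times(N-e_i)$ rectangle. By (G4), $c_{w,\mu}$ is then the coefficient in $\kappa(\Omega_N)$ of a Schubert class of codimension $|w|+|\mu|$. Brion's theorem gives part 2. ∎

## 5. Finiteness and the proof of Theorem 1

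### Proof of part 3 of Theorem 2

Finiteness is forced by the signs. Fix $w$. By Proposition 3.2, the power series
$$p_w=\sum_\mu c_{w,\mu}\prod_iG_{\mu_i}(x^i)$$
lies in $R(\mathbb G)$. So $p_w=q\big/\prod_{i,k}(1-x^i_k)^{l}$ for some polynomial $q$ and some $l\ge1$.

By part 2 and (G1), every contribution to the coefficient of a monomial $x^\alpha$ in $p_w$ is zero or has sign $(-1)^{|w|+|\alpha|-d}$. In particular there is no cancellation.

Fix one variable $t$ and a monomial in the other variables. The coefficient of that monomial in $p_w$ has the form $q_1(t)/(1-t)^l$, with $\deg q_1\le\deg q$. For $j>\deg q$, the coefficient of $t^j$ in this series is a polynomial function of $j$. Its values alternate weakly in sign, so that polynomial is zero.

Thus $p_w$ has degree at most $\deg q$ in each variable, and is a polynomial. Since there is no cancellation and $s_{\mu_i}(x^i)\ne0$, a nonzero $c_{w,\mu}$ forces $|\mu|\le\deg p_w$. There are finitely many $w$, so part 3 follows. ∎

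### The positive assertions of Theorem 1

Take $X_0$ to be a point and $T=0$. The classes $\kappa(\Omega)$ and $[\mathcal O_\Omega]$ have the same leading term, so Theorem 2 gives (b) over $\mathbb C$. They are equal if $\Omega$ has rational singularities, which gives (a) and (c) in that case.

For (b) over an arbitrary field, extend scalars to the algebraic closure. Then $\Omega$ becomes an effective invariant cycle. For quivers, Section 3 is valid in every characteristic, and the leading term of (5) is
$$\pi_*\Big([\Omega](\mathcal E)\prod_ic_{e_i}(\mathcal E_i)^{m_i}\Big)=\sum_{|\mu|=d}c_\mu(\Omega)\prod_is_{\mu_i}(\mathcal Q_i).$$
The class $[\Omega](\mathcal E)$ is represented by the effective cycle $(P\times_V\Omega)/\mathbb G$. Top Chern classes of globally generated bundles preserve effectivity [Fu, §12.1], as does proper pushforward. An effective cycle on a product of Grassmannians has nonnegative Schubert coefficients. This proves (b).

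### A counterexample to (a)

Let $Q$ have two vertices and three arrows $1\to2$, with $e_1=e_2=1$. Then $V=\mathbb C^3$, and $\mathbb G$ acts by scaling. The cone $\Omega$ over a smooth plane quartic is a quiver cycle. With $b=[E_1]$ and $u=[E_2]^{-1}$, we have
$$[\mathcal O_\Omega]=1-b^4u^4.$$

Put $x=1-b^{-1}$, so that $G_{(j)}(E_1)=x^j$. Put $\gamma_k=G_{(k)}(E_2-E_1^{\oplus3})$. By (1), $\gamma_k$ has degree at most $k$ in $u$. For $k\ge3$, the factorization formula [B1, Corollary 6.3] gives
$$\gamma_k=(1-u)^{k-3}(1-bu)^3.$$

If (a) held, then $1-b^4u^4$ would be a finite sum $\sum f_k\gamma_k$ with $f_k\in\mathbb Z[b^{-1}]$. Comparing the highest powers of $u$ gives $f_k=0$ for $k>4$, and then $f_4=-b$. This does not lie in $\mathbb Z[b^{-1}]$, a contradiction. Theorem 1 is proved. ∎

For comparison, blowing up the vertex of this cone gives
$$\kappa(\Omega)=-2+8bu-6b^2u^2=(8x+4\gamma_1)-(10x^2+14x\gamma_1+6\gamma_2)+(10x^2\gamma_1+6x\gamma_2).$$
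This expansion is finite and alternating, as Theorem 2 requires.

## 6. Orthogonal and symplectic loci

**Symmetric quivers.** Let $Q$ be acyclic, with an arrow-reversing involution $\sigma$. An orthogonal or symplectic representation [DW] has $E_{\sigma i}=E_i^*$, and its map along $\sigma a$ is a prescribed sign times the transpose of its map along $a$.

Choose an injective real function $\eta_0$ on the vertices that increases along arrows, and put $\eta=\eta_0-\eta_0\circ\sigma$. Then $\eta$ increases strictly along arrows, changes sign under $\sigma$, and vanishes exactly at the fixed vertices. Number the vertices with $\eta>0$ as $1,\dots,n$, in weakly increasing order of $\eta$.

Every $\sigma$-orbit of arrows contains an arrow whose head is one of these vertices, say $i$. If its tail $j$ has $\eta(j)\ge0$, the orbit contributes $\operatorname{Hom}(E_j,E_i)$ to the representation space, and we make $E_j$ a summand of $M_i$. Otherwise it contributes $E_{\sigma j}\otimes E_i$, $\operatorname{Sym}^2E_i$ or $\bigwedge^2E_i$, which we make a summand of $T$. This defines a triangular system, in which the spaces at fixed vertices are trivial representations. Theorem 2 gives the following.

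**Corollary 6.1.** *Let $\Omega$ be an irreducible invariant closed variety of orthogonal or symplectic representations of an acyclic symmetric quiver. Its $\mathbb G$-equivariant class is a nonnegative combination of the products $\prod_{i=1}^ns_{\mu_i}(E_i-M_i)$ with $\ell(\mu_i)\le e_i$. If $\Omega$ has rational singularities, the corresponding expansion of $[\mathcal O_\Omega]$ is finite and has alternating signs.*

If $\sigma$ fixes no vertex, $\mathbb G$ is the full base change group. Otherwise the corollary describes loci for which the bundles at the fixed vertices are trivial.

**Isotropic flags.** Let $X_0$ be an orthogonal or symplectic Grassmannian with tautological subbundle $S$. Take $M_1=S^*$, $M_i=E_{i-1}$ for $i>1$, and $T=0$. The locus in $V$ where all the maps are surjective is a principal $\mathbb G$-bundle over an isotropic partial flag variety. Apply Theorem 2 to the closure of the preimage of a Schubert variety, and restrict to this locus.

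Schubert varieties have rational singularities. So we obtain an alternating expansion of the Schubert structure sheaf in the products $\mathcal O^w\prod G_{\mu_i}(E_i-M_i)$. Its lowest-degree part is a positive sum of theta or eta polynomials times Schur polynomials. This is the shape of Tamvakis's formulas [T2, §§3.5, 4.6] for a trivial reference flag.

## 7. A combinatorial rule in type A

Let $Q$ now be a path with vertices $1,\dots,n$ from left to right, with arbitrary orientation. Let $\Omega$ be an orbit closure of codimension $d$. Add vertices $0$ and $n+1$ of dimension zero, with arrows $0\to1$ and $n\leftarrow n+1$. Edge $j$ joins vertices $j$ and $j+1$.

We draw wiring diagrams on horizontal levels indexed by $\mathbb Z$, increasing downward. A finitely supported permutation with reduced word $a_1\cdots a_l$ is drawn from left to right, with the $k$-th crossing between levels $a_k$ and $a_k+1$.

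Choose integers $p_i,q_i$ with $q_i-p_i=e_i$, such that $p_j=p_{j+1}$ if edge $j$ points right and $q_j=q_{j+1}$ if it points left. *Column $i$* is a vertical line with *dots* at levels $p_i+1,\dots,q_i$. Let $z^i=(z^i_1,\dots,z^i_{e_i})$ be the Chern roots of $E_i$.

### Edge diagrams

An *edge diagram* $w=(w_0,\dots,w_n)$ has a *panel* between columns $j$ and $j+1$ for each edge $j$. This panel contains a permutation $w_j$ of the levels $>p_j$ if the edge points right, and of the levels $\le q_j$ if it points left. Wires in adjacent panels are joined at the dots. All other wire ends are *loose*.

A *strand* is a maximal chain of wires. The strands pair off the loose ends, and we call this pairing the *matching*. A strand with dots in columns $i,\dots,j$ represents the indecomposable representation with that support, and a strand without dots represents zero. So the matching determines an orbit.

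The weight of a right-pointing panel is the double Schubert polynomial $\mathfrak S_{w_j}(z^{j+1};z^j)$. Here level $p_j+k$ is relabelled $k$, and missing variables are set to zero. The weight of a left-pointing panel is defined in the same way after rotating it by $180^\circ$, which also reverses the order of the roots in both columns. Let $\mathfrak S(w)$ be the product of the weights.

We use the following results of Buch and Rimányi [BR, Lemma 1, Proposition 1, Corollary 2, Theorem 1].

- **(E1)** Every edge diagram for the dense orbit of $\Omega$ has at least $d$ crossings. Diagrams with exactly $d$ crossings exist, and are called *minimal*.
- **(E2)** Any two minimal diagrams are related by sliding crossings through columns of dots. In particular they have the same matching.
- **(E3)** $[\Omega]=\sum_{w\text{ minimal}}\mathfrak S(w)$.

They use only the shortest permutation with given connections between dots. Allowing the others adds only non-minimal diagrams.

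In a minimal diagram no two strands cross twice. Also, two strands do not cross if they begin in the same panel or end in the same panel. In each case, removing the offending crossings would contradict (E1).

### Vertex diagrams

A *vertex diagram* $v=(v_1,\dots,v_n)$ consists of finitely supported permutations of $\mathbb Z$, drawn in consecutive *boxes*. Between boxes $j$ and $j+1$, wires are joined at the levels in the *gate*
$$(-\infty,q_j]\ \text{ if } j\to j+1,\qquad\qquad (p_{j+1},\infty)\ \text{ if } j\leftarrow j+1.$$
All other ends are loose. Strands and matchings are defined as before.

An edge diagram $w$ gives a picture $\bar w$ of this kind. Box $i$ contains column $i$ and the panels of the edges pointing to $i$, in their left-to-right order. The panels are extended by horizontal wires on all the other levels.

Following the definitions one edge at a time gives two facts about $\bar w$.

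- **(V1)** A wire that meets column $i$ below the dots has no crossing to the right of that column. To the left, it runs without crossings to a loose right end of the nearest right-pointing panel.
- **(V2)** A wire that meets column $i$ above the dots has no crossing to the left of that column. To the right, it runs without crossings to a loose left end of the nearest left-pointing panel.

The remaining loose ends of $w$ lie outside the gates and stay loose. So $\bar w$ arises from $w$ by prolonging loose ends horizontally, in a way that does not depend on $w$. No strands are merged and no crossings are added.

Fix a minimal diagram $w^\circ$; one is constructed explicitly in [BR, Proposition 1]. Let $\mathcal D(\Omega)$ be the set of vertex diagrams that have the matching of $\bar w^\circ$ and in which no two strands cross twice.

Let $F_v=\sum_\lambda a^v_\lambda s_\lambda$ be the Stanley symmetric function of $v$, in the convention of [T2, §1.3], where it is denoted $G_v$. The integers $a^v_\lambda\ge0$ count Edelman–Greene tableaux [EG], and $a^v_\lambda=a^{v^{-1}}_{\lambda'}$.

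**Theorem 3.** *The set $\mathcal D(\Omega)$ is finite, and*
$$[\Omega]=\sum_{v\in\mathcal D(\Omega)}\prod_iF_{v_i}(E_i-M_i).$$
*For $|\mu|=d$, the quiver coefficients are*
$$c_\mu(\Omega)=\sum_{v\in\mathcal D(\Omega)}\prod_ia^{v_i}_{\mu_i}.$$

For the linear orientation this is the stable component formula of [KMS].

*Proof.* **Step 1: the matching determines the crossings.** Consider two strands of a vertex diagram that meet a common box. At least one of them begins at the left side of their first common box. There, all loose ends lie on one side of the gate. So the matching determines which of the two strands is initially on top. Likewise it determines which is on top at the right side of their last common box.

Consequently, in all members of $\mathcal D(\Omega)$ the same pairs of strands cross, and in each pair the same strand rises. In particular, every member has $d$ crossings. By (E1) and (E2), an edge diagram $w$ is therefore minimal for $\Omega$ if and only if $\bar w$ has the matching of $\bar w^\circ$ and no double crossing.

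**Step 2: if $v\in\mathcal D(\Omega)$ and $a^{v_i}_\lambda\ne0$, then $\ell(\lambda)\le e_i$.** Since $s_{\lambda'}$ occurs in $F_{v_i^{-1}}$, some reduced word of $v_i$ contains a strictly increasing run of length $\ell(\lambda)$. The crossings in an increasing run have distinct rising strands. So it suffices to show that at most $e_i$ strands rise in box $i$.

Suppose that $\alpha$ rises across $\beta$ in box $i$ of $v$. By Step 1, the corresponding strands of $\bar w^\circ$ both meet column $i$, and $\alpha$ rises across $\beta$ somewhere in $\bar w^\circ$.

If $\alpha$ met column $i$ below the dots, then by (V1) this crossing would be to the left of the column. Then $\beta$ would meet the column below $\alpha$. By (V1) the two strands would end in the same panel of $w^\circ$, contradicting minimality. In the same way, (V2) shows that $\alpha$ cannot meet the column above the dots. So $\alpha$ is one of the $e_i$ strands through the dots.

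**Step 3: regroup the weights.** Restrict to levels in $[-L,L]$, for $L$ large. Let $\mathcal N$ be the nilCoxeter algebra on these levels, over the polynomial ring in the Chern roots. Its generator $u_a$ exchanges levels $a$ and $a+1$, and it has basis $\{u_v\}$.

Let $A(t)=\prod_a(1+tu_a)$, with the factors in decreasing order of $a$. Let $A_{\ge c}(t)$ and $A_{<c}(t)$ be the subproducts over $a\ge c$ and $a<c$. The elements $A(t)$ commute with each other [FS]. With products taken in increasing order of $k$, define
$$D_i=\prod_{k=1}^{e_i}A_{\ge p_i+k}(z^i_k),\qquad C_i=\prod_{k=1}^{e_i}A_{<p_i+k}(z^i_k),\qquad A_i=\prod_{k=1}^{e_i}A(z^i_k).$$
Since $A_{<c}$ commutes with $A_{\ge c'}$ for $c'>c$, we have $A_i=D_iC_i$. A factorization of this kind is used in the proof of [T2, Lemma 2.2].

For each edge $j$, define
$$(R_j,g_j)=\begin{cases}(D_j^{-1}D_{j+1},\ C_j)&\text{if } j\to j+1,\\[2pt] (C_jC_{j+1}^{-1},\ D_{j+1}^{-1})&\text{if } j\leftarrow j+1.\end{cases}$$
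The weight of panel $j$ is the coefficient of $u_{w_j}$ in $R_j$. For a right-pointing edge, this is the Fomin–Stanley formula [FS], [T2, (1.1)]. For a left-pointing edge it follows by rotation, which is the anti-isomorphism $u_a\mapsto u_{q_j-a}$. Note that $g_0=g_n=1$, and that each other $g_j$ involves only generators whose two levels lie in gate $j$.

Let $B_i$ be the left-to-right product of the $R_j$ over the edges pointing to $i$. Put
$$B_i'=A_{i-1}^{-\epsilon}A_iA_{i+1}^{-\epsilon'},$$
where $\epsilon,\epsilon'\in\{0,1\}$ record whether edges $i-1$ and $i$ point to $i$. The coefficient of $u_v$ in $B_i'$ is $F_v(E_i-M_i)$; see [T2, §1.3]. We claim that
$$B_i'=g_{i-1}^{-1}B_i\,g_i.\tag{7}$$
Indeed, $A_{i-1}^{-\epsilon}D_i$ equals $g_{i-1}^{-1}R_{i-1}$ if $\epsilon=1$, and $g_{i-1}^{-1}$ if $\epsilon=0$. Similarly, $C_iA_{i+1}^{-\epsilon'}$ equals $R_ig_i$ if $\epsilon'=1$, and $g_i$ if $\epsilon'=0$. Multiplying these gives (7).

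Define a linear functional $\theta$ on $\mathcal N^{\otimes n}$ by sending $u_{v_1}\otimes\dots\otimes u_{v_n}$ to $1$ if $v\in\mathcal D(\Omega)$, and to $0$ otherwise. On a tensor of arbitrary words in the generators, $\theta$ is $1$ if the picture has the matching of $\bar w^\circ$ and no double crossing, and is $0$ otherwise.

Sliding a crossing through a gate changes neither condition. So under $\theta$ we may move $g_j$ from the right end of factor $j$ to the left end of factor $j+1$. By (7), Step 1 and (E3),
$$\theta(B_1'\otimes\dots\otimes B_n')=\theta(B_1\otimes\dots\otimes B_n)=\sum_{w\text{ minimal}}\mathfrak S(w)=[\Omega].$$
The left side is $\sum\prod_iF_{v_i}(E_i-M_i)$, summed over the members of $\mathcal D(\Omega)$ supported in $[-L,L]$.

By Step 2, expanding each $F_{v_i}$ in Schur functions produces only elements of Buch's basis. Each diagram therefore contributes at least $1$ to $\sum_{|\mu|=d}c_\mu(\Omega)$, a number that is independent of $L$. So $\mathcal D(\Omega)$ is finite, and both formulas follow by taking $L$ large. ∎

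**Example.** Take $1\to2\leftarrow3$ with $e=(1,2,1)$, and let $\Omega$ be the locus where $E_3\to E_2$ vanishes. Place the dots at levels $\{1\}$, $\{1,2\}$ and $\{2\}$. The gates are $(-\infty,1]$ and $[2,\infty)$. In terms of reduced words, $\mathcal D(\Omega)$ consists of $(\varnothing,01,\varnothing)$ and $(0,1,\varnothing)$. Theorem 3 gives
$$[\Omega]=s_{11}(E_2-E_1-E_3)+s_1(E_1)\,s_1(E_2-E_1-E_3),$$
which is indeed $c_2(E_2-E_3)$.
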